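\documentclass[12pt]{article}
\usepackage{times,amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\title{Optimal sampling discretization of $L^p$ norms for $0<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $0<p\leq 2$ and a subspace $V_n\subset L^p(D,\mu)$ of dimension $n$, we show that $Cn/\eps^2$ weighted point evaluations reproduce $\int|v|^pd\mu$ up to a factor $1\pm\eps$ for all $v\in V_n$, with $C$ a universal constant. This budget is optimal in both $n$ and $\eps$ when $\eps\geq n^{-1/2}$. In particular, every $n$-dimensional subspace of $L^p$ embeds almost isometrically into $\ell_p^m$ with $m$ proportional to $n$. This settles a long-standing question, whose answer in this range was known for $p=1$ and $p=2$ only. We also extend the Kadison--Singer partition theorem of Marcus, Spielman and Srivastava from squares to $p$-th powers, for every $0<p<2$. As a consequence, the weights can be taken equal, with a budget proportional to the maximum of the inverse Christoffel function.
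\end{abstract}

\section{Introduction}

We consider a measure space $(D,\mu)$, an exponent $p>0$, and a space $V_n\subset L^p=L^p(D,\mu)$ of finite dimension $n$. Its elements are defined everywhere by fixing representatives of a basis. Scalars are complex, and the real case follows by complexification. For a sample $X=\{x^1,\dots,x^m\}$ with positive weights $w_1,\dots,w_m$, we write
\[
\|v\|^p:=\int_D|v|^pd\mu\quad\text{and}\quad \|v\|_X^p:=\sum_{i=1}^m w_i|v(x^i)|^p .
\]
The discretization problem asks for the smallest budget $m$ that allows the framing
\begin{equation}
(1-\eps)\|v\|^p\leq\|v\|_X^p\leq(1+\eps)\|v\|^p,\qquad v\in V_n.
\label{framing}
\end{equation}

For $p=2$, independent points require in general a budget of order $n\log n$. The logarithm is removed by the sparsification theorems of \cite{BSS,MSS}, and Dolbeault and Cohen \cite{DC} deduced from \cite{MSS} that $\mathcal O(n)$ random evaluations give near-best $L^2$ approximation. These results rest on Gram matrices, which have no counterpart for $p<2$. Whether the logarithm is needed in that range is a question going back to \cite{Sch,BLM,T1}, see \cite{JS,DKT}. It was recently answered for $p=1$ in \cite{RR2}. For $0<p<1$ and $1<p<2$, the best bound known to us is $n\log n$, see \cite{DK1}.

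Our first result answers the question in the whole range.

\begin{theorem}
\label{weighted}
There is a universal constant $C$ with the following property. For any $p\in(0,2]$, any $\eps\in(0,1)$ and any $V_n\subset L^p$ of dimension $n$, there exists a random weighted sample $X$ such that, almost surely, \eqref{framing} holds and
\[
m\leq C\,\frac n{\eps^2}.
\]
In addition, $\E(\|u\|_X^p)\leq 2\|u\|^p$ for all $u\in L^p$.
\end{theorem}

The order $n/\eps^2$ cannot be improved for any $p$ when $\eps\geq n^{-1/2}$, see Remark \ref{sharp}. Our second result dispenses with the weights. We use the exponent
\[
\gamma:=\frac12\quad\text{if }1<p<2,\qquad \gamma:=\frac p{22}\quad\text{if }0<p\leq1 .
\]

\begin{theorem}
\label{equal}
Let $0<p<2$ and $\eps\in(0,1)$. Assume that $\mu$ is a probability measure and that $V_n\subset L^2$ satisfies
\begin{equation}
|v(x)|^2\leq\kappa\int_D|v|^2d\mu,\qquad v\in V_n,\ x\in D.
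\label{nikolskii}
\end{equation}
Then \eqref{framing} holds with equal weights $w_i=1/m$ for some sample of $m\leq C_p\,\kappa\,\eps^{-1/\gamma}$ points, not necessarily distinct.
\end{theorem}

The best constant $\kappa$ in \eqref{nikolskii} is the supremum of the inverse Christoffel function. For instance $\kappa=n$ for trigonometric polynomials with any $n$ frequencies. Theorem \ref{equal} is obtained by iterating the following version of the Kadison--Singer theorem \cite{MSS} for $p$-th powers.

\begin{theorem}
\label{partition}
Let $0<p<2$ and $0<\delta\leq1$, and let $E\subset\CC^m$ be a subspace such that
\begin{equation}
|z_i|^2\leq\delta\sum_{k=1}^m|z_k|^2,\qquad z\in E,\ i=1,\dots,m.
\label{leverage}
\end{equation}
Then there exist signs $\sigma_1,\dots,\sigma_m\in\{-1,1\}$ such that
\begin{equation}
\Big|\sum_{i=1}^m\sigma_i|z_i|^p\Big|\leq C_p\,\delta^\gamma\sum_{i=1}^m|z_i|^p,\qquad z\in E.
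\label{KSp}
\end{equation}
The same signs satisfy
\begin{equation}
\Big|\sum_{i=1}^m\sigma_i\Big|\leq C\quad\text{and}\quad
\Big|\sum_{i=1}^m\sigma_i|z_i|^2\Big|\leq C\sqrt\delta\,\ln\frac2\delta\,\sum_{i=1}^m|z_i|^2,\qquad z\in E.
\label{KS2}
\end{equation}
\end{theorem}

Assumption \eqref{leverage} is exactly the one of \cite{MSS}. It means that $z_i=\langle x,a_i\rangle$ for vectors with $\sum a_ia_i^*=I$ and $|a_i|^2\leq\delta$.

The randomness in Theorem \ref{weighted} allows one to argue as in Lemma 1 of \cite{DC}, and to extend the main theorem of that paper.

\begin{corollary}
\label{approx}
Let $X$ be given by Theorem \ref{weighted} with $\eps=\frac12$. For $u\in L^p$, let $\tilde u$ be a measurably chosen minimizer of $\|u-v\|_X$ over $v\in V_n$. Then
\[
\E(\|u-\tilde u\|^p)\leq 34\min_{v\in V_n}\|u-v\|^p .
\]
\end{corollary}

\begin{proof}
Fix $v\in V_n$. Since $|a+b|^p\leq2|a|^p+2|b|^p$, we have
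\[
\|u-\tilde u\|^p\leq2\|u-v\|^p+4\|v-\tilde u\|_X^p\leq 2\|u-v\|^p+16\|u-v\|_X^p,
\]
and the last term has expectation at most $32\|u-v\|^p$.
\end{proof}

The three theorems come from one observation. By convex duality, an obstruction to sparsification is a sum $f=\sum_k|v_k|^p$ of arbitrarily many terms $v_k\in V_n$. Such sums do not belong to a space of small dimension. However, if the $\theta_k$ are independent $p$-stable variables, the single random element $\sum_k\theta_kv_k$ of $V_n$ has at each point $x$ a law that determines $f(x)$. After truncation, the functions $f$ are therefore no more correlated with random signs than the level sets of $V_n$ are.

We make this precise in section 2, and prove Theorem \ref{weighted} in section 3. In section 4, we reduce Theorem \ref{partition} to an estimate on blocks of indices. This estimate is established in section 5, which ends with the proofs of Theorems \ref{partition} and \ref{equal}. Earlier work is discussed in section 6, and algorithmic questions in section 7. Throughout, $C$ denotes universal constants and $C_p$ constants depending only on $p$, whose values may change from line to line.

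\section{Stable combinations}

We shall often use the contraction principle \cite{LeT} in the following form.

\begin{lemma}
\label{contraction}
Let $(g_i)$ be finitely many independent, symmetric, integrable real variables. Let $F_i$ and $R$ be real functions on a set $T$, and let $\psi_i:\R\to\R$ be $L$-Lipschitz. Then
\[
\E\sup_{t\in T}\Big[\sum_ig_i\psi_i(F_i(t))-R(t)\Big]\leq\E\sup_{t\in T}\Big[L\sum_ig_iF_i(t)-R(t)\Big].
\]
\end{lemma}

\begin{proof}
We treat one index $i$ at a time, and call $A(t)$ the sum of all other terms. The average of the supremum over the sign of $g_i$ is at most
\[
\frac12\sup_{t,t'}\big[A(t)+A(t')+L|g_i|\,|F_i(t)-F_i(t')|\big].
\]
As $t$ and $t'$ play symmetric roles, the last absolute value can be removed. This gives the same average with $LF_i$ in place of $\psi_i\circ F_i$.
\end{proof}

Let $0<p\leq2$ and let $E\subset\CC^m$ be a subspace. To any finite family $\mathbf z=(z^1,\dots,z^r)$ in $E$ we associate the vector $f=f(\mathbf z)\in\R^m$ with coordinates
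\[
f_i:=\sum_{k=1}^r|z_i^k|^p .
\]
These vectors form a convex cone $\cC$. For a function $q$ on $E$, we write $q(\mathbf z):=\sum_kq(z^k)$.

Let $\theta$ be an isotropic complex $p$-stable variable, characterized by $\E\,e^{{\rm i}\re(s\theta)}=e^{-|s|^p}$ for $s\in\CC$, see \cite{ST}. It satisfies
\begin{equation}
\mathbb P(|\theta|\geq t)\leq C_p\,t^{-p},\qquad t>0,
\label{tail}
\end{equation}
so its moments of order less than $p$ are finite. If $\theta_1,\dots,\theta_r$ are independent copies of $\theta$, the random vector
\[
y(\mathbf z):=\sum_{k=1}^r\theta_kz^k
\]
belongs to $E$, and its $i$-th coordinate has the law of $f_i^{1/p}\theta$. Finally, we set $\phi(t):=1-e^{-t^2/2}$. This function is $1$-Lipschitz with values in $[0,1]$.

\begin{lemma}
\label{linearization}
Let $B\subset\{1,\dots,m\}$ and let $(g_i)_{i\in B}$ be as in Lemma \ref{contraction}. Let $q,R:E\to[0,\infty)$ be Borel functions and $c\geq0$ be such that
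\begin{equation}
\E_\theta\,R(y(\mathbf z))\leq c+q(\mathbf z)
\label{penalty}
\end{equation}
for all families $\mathbf z$. Then
\[
\E\sup_{\mathbf z}\Big[\sum_{i\in B}g_i\min(f_i,1)-q(\mathbf z)\Big]\leq c+\E\sup_{y\in E}\Big[20\sum_{i\in B}g_i\phi(\re y_i)-R(y)\Big].
\]
\end{lemma}

\begin{proof}
Let $N$ be a standard real Gaussian variable. Since $e^{-t^2/2}=\E\,e^{{\rm i}tN}$,
\[
G(s):=\E\,\phi\big(\re(s^{1/p}\theta)\big)=1-\E\,e^{-s|N|^p},\qquad s\geq0 .
\]
The function $G$ is increasing, and for $s\leq1$,
\[
G'(s)\geq\E\big(|N|^pe^{-|N|^p}\big)\geq\tfrac14e^{-1/4}\,\mathbb P\big(\tfrac12\leq|N|\leq1\big)\geq\tfrac1{20}.
\]
Hence $\min(s,1)=\psi(G(s))$ for a $20$-Lipschitz function $\psi$, and Lemma \ref{contraction} allows us to replace $\min(f_i,1)$ by $20\,G(f_i)$. For fixed $g$ and $\mathbf z$, and with $y=y(\mathbf z)$,
\[
20\sum_{i\in B}g_iG(f_i)-q(\mathbf z)\leq c+\E_\theta\Big[20\sum_{i\in B}g_i\phi(\re y_i)-R(y)\Big].
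\]
It remains to bound this expectation by the supremum over $y\in E$.
\end{proof}

For Theorem \ref{weighted} we only need the case $q=R=0$.

\begin{lemma}
\label{rademacher}
If $\dim E\leq n$ and $(\sigma_i)_{i\in B}$ are independent uniform signs, then
\[
\E\sup_{f\in\cC}\sum_{i\in B}\sigma_i\min(f_i,1)\leq C_1\sqrt{n|B|},
\]
with a universal constant $C_1$.
\end{lemma}

\begin{proof}
We have $\phi(t)=\int_0^\infty(\mathbf 1_{t>s}+\mathbf 1_{-t>s})\phi'(s)\,ds$, and $\phi'(s)\,ds$ is a probability measure on $(0,\infty)$. Since $E$ is invariant under multiplication by $\pm1/s$, Lemma \ref{linearization} bounds the left side by
\[
40\;\E\sup_{S\in\mathcal S}\sum_{i\in S}\sigma_i,\qquad \mathcal S:=\big\{\{i\in B:\re y_i>1\}\;:\;y\in E\big\}.
\]
The real space $\re E$ has dimension at most $2n$, so $\mathcal S$ has Vapnik--Chervonenkis dimension at most $2n+1$. For a class of subsets of $B$ of dimension $d$, the last expectation is at most $C\sqrt{d|B|}$, see \cite[Section 8.3]{V}.
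\end{proof}

\section{Random subsampling}

The next lemma removes a fixed proportion of the points at the price of a relative error of order $\sqrt{n/m}$.

\begin{lemma}
\label{partial}
Let $0<p\leq2$, $m\geq2$, and let $E\subset\CC^m$ have dimension at most $n$. There exists $s\in[-1,1]^m$, with at least $m/24$ coordinates equal to $1$ and at least $m/24$ equal to $-1$, such that
\[
\Big|\sum_{i=1}^ms_i|z_i|^p\Big|\leq C_2\sqrt{\frac nm}\,\sum_{i=1}^m|z_i|^p,\qquad z\in E,
\]
with a universal constant $C_2$.
\end{lemma}

\begin{proof}
We may assume $E\neq\{0\}$. Let $r:=\lfloor m/2\rfloor\geq m/3$ and $\eta:=64\,C_1\sqrt{n/r}$. Define $A:\R^m\to\R^r$ by $(Af)_j=f_{2j-1}-f_{2j}$, and consider the compact convex set
\[
\mathcal B:=\conv\Big\{\pm A\big((|z_i|^p)_{i\leq m}\big)\;:\;z\in E,\ \sum_i|z_i|^p=1\Big\}.
\]
The set $K:=\{t\in\R^r:\langle t,b\rangle\leq\eta\text{ for all }b\in\mathcal B\}$ is closed and convex, with the origin in its interior. It is enough to find $t\in K\cap[-1,1]^r$ with at least $r/8$ coordinates of modulus one, since we can then take $s=A^{\rm T}t$.

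For $\sigma\in\{-1,1\}^r$, let $t$ maximize $\langle\sigma,t\rangle$ over $K\cap[-1,1]^r$, and let $I(\sigma):=\{j:|t_j|=1\}$. The two convex sets have a common interior point, so the optimality condition reads $\sigma=a+a'$, where $a$ and $a'$ are outer normal vectors at $t$ to $K$ and to the cube. The vector $a'$ is supported in $I(\sigma)$ and $\langle a',t\rangle\geq0$. Therefore
\[
\sup_{t'\in K}\langle a,t'\rangle=\langle a,t\rangle\leq\langle\sigma,t\rangle\leq r,
\]
and the bipolar theorem gives $a\in\frac r\eta\mathcal B$. In other words, there are $f,f'\in\cC$ such that
\begin{equation}
\sum_{i=1}^m(f_i+f_i')\leq\frac r\eta\quad\text{and}\quad \sigma_j=\big(A(f-f')\big)_j,\qquad j\notin I(\sigma).
\label{certificate}
\end{equation}

Let $M:=4/\eta$ and $\bar f_i:=\min(f_i,M)$, and let $\psi$ be the nearest point map from $\R$ to $[-1,1]$. By \eqref{certificate}, at most $r/4$ indices $i$ satisfy $\max(f_i,f_i')>M$. Thus $\sigma_j=(A(\bar f-\bar f'))_j$ for all but $|I(\sigma)|+r/4$ values of $j$, and
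\[
S(\sigma):=\sup_{f,f'\in\cC}\sum_{j=1}^r\sigma_j\,\psi\big((A(\bar f-\bar f'))_j\big)\geq\frac r2-2|I(\sigma)|.
\]
Now take $\sigma$ uniformly at random. We remove $\psi$ by Lemma \ref{contraction}, and split the result into four sums. Since $\cC$ is a cone, Lemma \ref{rademacher} applies to each of them and gives
\[
\E\,S(\sigma)\leq4MC_1\sqrt{nr}=\frac r4 .
\]
Hence $|I(\sigma)|\geq r/8$ for some $\sigma$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{weighted}:}
Let $(L_1,\dots,L_n)$ be a basis of $V_n$, and let $\varrho$ be the probability density proportional to $\sum_j|L_j|^p$. We draw $M$ independent points from $\varrho\,d\mu$, with weights $w_i=(M\varrho(x^i))^{-1}$. The functions $c\mapsto|\sum_jc_jL_j(x)|^p/\varrho(x)$ are bounded and equicontinuous on the unit sphere of $\CC^n$, uniformly in $x$. By the law of large numbers, \eqref{framing} holds with $\eps/4$ in place of $\eps$, with probability at least $\frac12$, if $M$ is large enough. We condition on this event. The resulting sample $Y$ satisfies
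\begin{equation}
\E(\|u\|_Y^p)\leq2\|u\|^p,\qquad u\in L^p.
\label{expectation}
\end{equation}

Let $m_*:=(192\,C_2)^2n/\eps^2$, where we assume $C_2\geq1$. As long as the current sample has $m>m_*$ points, we apply Lemma \ref{partial} to
\[
E=\big\{(w_i^{1/p}v(x^i))_{i\leq m}\;:\;v\in V_n\big\}.
\]
We take the lexicographically smallest admissible $s$, which is a Borel function of the sample. We then draw a single uniform sign $\tau$, replace each $w_i$ by $(1+\tau s_i)w_i$, and delete the points with zero weight.

Each step preserves the expectation of the weights, hence \eqref{expectation}. It multiplies the number of points by at most $23/24$, and $\|v\|_X^p$ by a factor within $1\pm C_2\sqrt{n/m}$, for every $v\in V_n$. Counting from the last step, these relative errors add up to at most
\[
C_2\sqrt{\frac n{m_*}}\,\sum_{k\geq0}\Big(\frac{23}{24}\Big)^{k/2}\leq48\,C_2\sqrt{\frac n{m_*}}=\frac\eps4 .
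\]
The final sample has at most $m_*$ points. It satisfies \eqref{framing}, because $(1-\eps/4)^2\geq1-\eps$ and $e^{\eps/2}\leq1+\eps$.
\hfill$\Box$

\begin{remark}
\label{sharp}
The optimality of the budget follows from the known obstruction to cut sparsification \cite{ACK}, and we include a direct argument. Let $\mu$ be uniform on $\{1,\dots,k\}^2$, and let $V_n$ consist of the functions $(a,b)\mapsto x_a+y_b$, so that $n=2k-1$. Assume that \eqref{framing} holds with $\eps\leq\frac12$ for a matrix of weights $(w_{ab})$ with $m\leq k^2/32$ nonzero entries.

Each row has sum at least $\frac1{2k}$, and half of the rows have at most $2m/k$ nonzero entries. These rows have Euclidean norm at least $(8km)^{-1/2}\geq2k^{-3/2}$. For sign vectors $x$ and $y$, applying \eqref{framing} to $x_a\pm y_b$ gives $|\sum_{a,b}(w_{ab}-k^{-2})x_ay_b|\leq\eps$. We maximize over $x$, average over $y$, and use Khintchine's inequality to get
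\[
\sqrt2\,\eps\geq\sum_a\Big(\sum_b(w_{ab}-k^{-2})^2\Big)^{1/2}\geq\frac k4\,(8km)^{-1/2}.
\]
Thus $m\geq\min\big(k^2/32,\,k/(256\eps^2)\big)$ in all cases. By symmetry, \eqref{nikolskii} holds here with $\kappa=n$. The exponent $\gamma=\frac12$ is therefore optimal in Theorems \ref{equal} and \ref{partition}.
\end{remark}

\section{Splitting the sample}

The vector $s$ of Lemma \ref{partial} has fractional coordinates. Rounding them by repeated use of that lemma would bring a logarithm back. We rely instead on a balancing principle from the recent solution of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}. The form and the proof given here follow Karingula and Lovett \cite{KaL}. For a probability measure $\pi$ on $\R^d$ and $a\in\R^d$, we denote by ${\rm d}(\pi,a)\in[0,1]$ the total variation distance between $\pi$ and its translate by $a$.

\begin{lemma}
\label{balancing}
Let $\pi$ be a probability measure with finite first moment and mean $\bar\pi$, concentrated on a Borel set $A\subset\R^d$. If $a_1,\dots,a_m\in\R^d$ satisfy ${\rm d}(\pi,6a_i)\leq\frac13$, there are signs such that
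\[
\bar\pi+\sum_{i=1}^m\sigma_ia_i\in\conv A .
\]
\end{lemma}

\begin{proof}
We use induction on $m$, for all $d$ at once. The case $m=0$ is the standard fact that $\bar\pi\in\conv A$. For $m\geq1$, let $a:=3a_m$ and let $\pi_\pm$ be the translates of $\pi$ by $\pm a$. Define a probability measure on $\R^{d+1}$ by
\[
\pi':=\tfrac12\max(\pi_+,\pi_-)\otimes\delta_0+\tfrac12\min(\pi_+,\pi_-)\otimes\delta_1 .
\]
Its mean is $(\bar\pi,b)$ with $b=\frac12(1-{\rm d}(\pi,6a_m))\geq\frac13$. Sorting a pair of numbers is a contraction in $\ell^1$, so ${\rm d}(\pi',(6a_i,0))\leq{\rm d}(\pi,6a_i)$. Moreover $\pi'$ is concentrated on the points $(x,0)$ such that one of $x\pm a$ lies in $A$, and the points $(x,1)$ such that both do.

By induction, there are signs such that $(x,b)$ is a convex combination of such points, where $x=\bar\pi+\sum_{i<m}\sigma_ia_i$. The points of the second kind have total weight $b$. We move each point of the first kind into $A$, and those of the second kind by any multiple of $a$ between $-a$ and $a$. This shows that $x+ta\in\conv A$ for all $t\in[t_0-b,t_0+b]$, where $|t_0|\leq1-b\leq\frac23$. This interval contains $\frac13$ or $-\frac13$.
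\end{proof}

We shall apply this lemma to measures on the dual cone
\[
\cC^*:=\Big\{w\in\R^m:\sum_{i=1}^mw_i|z_i|^p\geq0\text{ for all }z\in E\Big\}.
\]
Let $\mathcal P$ be the set of probability densities $\pi$ on $\R^m$ that have a finite first moment, vanish outside $\cC^*$, and satisfy
\begin{equation}
\pi(w+te_i)\geq e^{-2t}\pi(w),\qquad t\geq0,
\label{shift}
\end{equation}
for all $w$ and all canonical vectors $e_i$. This set is convex, and \eqref{shift} implies ${\rm d}(\pi,te_i)\leq2|t|$. Our aim is to find an element of $\mathcal P$ whose mean has only small coordinates.

From now on, the $g_i$ are independent Laplace variables, with density $\frac12e^{-|t|}$. We call \emph{slack} a continuous function $q:E\to[0,\infty)$ with $q(tz)=t^pq(z)$ for $t\geq0$. For $B\subset\{1,\dots,m\}$, we define
\begin{align*}
K(B,q)&:=\Big\{w\in\R^B:\sum_{i\in B}w_i|z_i|^p+q(z)\geq0\text{ for all }z\in E\Big\},\\
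\Delta(B,q)&:=\E\sup_{\mathbf z}\Big[\sum_{i\in B}g_i\min(f_i,1)-q(\mathbf z)\Big].
\end{align*}
The set $K(B,q)$ is closed, and stable under increasing any coordinate.

\begin{lemma}
\label{oneblock}
Let $q$ be a slack with $\Lambda:=\sum_{k\geq0}\Delta(B,2^kq)<\infty$. Then there is a probability density $\pi$ on $\R^B$, vanishing outside $K(B,2q)$ and satisfying \eqref{shift}, whose mean obeys
\[
\sum_{i\in B}\max(\bar\pi_i,0)\leq9\Lambda .
\]
\end{lemma}

\begin{proof}
We first correct the vector $g$ so that it falls in $K(B,q)$. Let
\[
d(g):=\sup_{\mathbf z}\Big[-\sum_{i\in B}g_i\min(f_i,1)-q(\mathbf z)\Big]\geq0,
\]
which has expectation $\Delta(B,q)$. Let $H$ be the simplex of vectors $h\in[0,\infty)^B$ with $\|h\|_1\leq d(g)$. For any family $\mathbf z$,
\[
\max_{h\in H}\Big[\sum_{i\in B}(g_i+h_i)f_i+q(\mathbf z)\Big]=d(g)\max_{i\in B}f_i+\sum_{i\in B}g_if_i+q(\mathbf z)\geq0.
\]
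Indeed, this is obvious if $f$ vanishes on $B$, and otherwise we can rescale $\mathbf z$ so that $\max_Bf_i=1$. The pairs $(f(\mathbf z),q(\mathbf z))$ form a convex cone, so by the minimax theorem one $h\in H$ works for all $\mathbf z$. That is, $g+h\in K(B,q)$. The choice is measurable if we take such an $h$ of least Euclidean norm.

Next, we hide each correction in a smaller noise. Apply the first step to independent copies $g^0,g^1,\dots$ of $g$, with slacks $2^kq$. We obtain $h^k=h^k(g^k)\geq0$ with $\sum_k\E\|h^k\|_1\leq\Lambda$. Almost surely,
\[
W:=\sum_{k\geq0}4^{-k}(g^k+h^k)\in K:=K(B,2q),
\]
and $\|\E W\|_1\leq\Lambda$. We can also write $W=\sum_k4^{-k}\tilde g^k$, where $\tilde g^0=g^0$ and $\tilde g^k=g^k+4h^{k-1}$. The vectors $\tilde g^0,\dots,\tilde g^{k-1}$ determine $h^{k-1}$, and conditionally on them $\tilde g^k$ is a Laplace vector translated by $4h^{k-1}$.

The relative entropy of a Laplace vector translated by $h$, with respect to the centered one, is at most $\|h\|_1$. Let $\nu$ be the law of $\sum_k4^{-k}g^k$. The chain rule, the data processing inequality and the lower semicontinuity of relative entropy give
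\[
\KL({\rm law}(W)\,|\,\nu)\leq4\Lambda .
\]
Being a convolution with the Laplace law, $\nu$ has a density with $\nu(w+te_i)\geq e^{-|t|}\nu(w)$. Its coordinates are independent, with exponential moments of every order less than $1$.

Finally, for $\lambda\in[0,\frac12]^B$ we set
\[
Z(\lambda):=\int_Ke^{-\langle\lambda,w\rangle}\nu(w)\,dw .
\]
The Gibbs variational inequality yields $\ln Z(\lambda)\geq-\langle\lambda,\E W\rangle-4\Lambda\geq-\frac92\Lambda$. Choose $\lambda$ minimizing $Z$ on $[0,\frac12]^B$, and let
\[
\pi(w):=Z(\lambda)^{-1}\mathbf 1_K(w)\,e^{-\langle\lambda,w\rangle}\nu(w).
\]
It satisfies \eqref{shift}, since $K$ is stable under increasing a coordinate. Its mean is $\bar\pi=-\nabla\ln Z(\lambda)$. By minimality, $\lambda_i=\frac12$ when $\bar\pi_i>0$, and $\lambda_i=0$ when $\bar\pi_i<0$. Therefore
\[
\frac12\sum_{i\in B}\max(\bar\pi_i,0)=\langle\lambda,\bar\pi\rangle=-\ln Z(\lambda)-\KL(\pi\,|\,\nu)\leq\frac92\Lambda .\qedhere
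\]
\end{proof}

This controls the coordinates of the mean on average. To control each of them, we combine blocks of different sizes. A partition $B_0,\dots,B_J$ of $\{1,\dots,m\}$ is called \emph{dyadic} if $|B_j|\leq2^j$ for all $j$.

\begin{lemma}
\label{allblocks}
Let $\eps>0$. Assume that, for every dyadic partition, there are slacks $q_0,\dots,q_J$ such that
\begin{equation}
\sum_{j=0}^Jq_j(z)\leq\eps\sum_{i=1}^m|z_i|^p\quad\text{and}\quad\sum_{k\geq0}\Delta(B_j,2^kq_j)\leq\eps\,2^j
\label{sharing}
\end{equation}
for all $z\in E$ and all $j$. Then some $\pi\in\mathcal P$ satisfies $\bar\pi_i<21\eps$ for $i=1,\dots,m$.
\end{lemma}

\begin{proof}
The means of the elements of $\mathcal P$ form a convex set. If it were disjoint from the open orthant $(-\infty,21\eps)^m$, a hyperplane with nonnegative normal would separate the two sets. It is thus enough to find, for each $\alpha\in[0,1]^m$ with $\sum_i\alpha_i=1$, some $\pi\in\mathcal P$ with $\langle\alpha,\bar\pi\rangle\leq20\eps$.

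Relabel the indices so that $\alpha_1\geq\dots\geq\alpha_m$, and take $B_j=\{i\leq m:2^j\leq i<2^{j+1}\}$. Let $\pi$ be the product of the densities given by Lemma \ref{oneblock} for $(B_j,q_j)$, translated by $(2\eps,\dots,2\eps)$. The first inequality in \eqref{sharing} shows that $\pi\in\mathcal P$. The second one gives
\[
\langle\alpha,\bar\pi\rangle\leq2\eps+9\eps\sum_{j=0}^J2^j\alpha_{2^j}\leq20\eps .\qedhere
\]
\end{proof}

\section{Sharing the slack between blocks}

The difficulty in \eqref{sharing} is that the total slack must not grow with the number of blocks. This is where assumption \eqref{leverage} is used.

\begin{lemma}
\label{slacks}
Under assumption \eqref{leverage}, the hypothesis of Lemma \ref{allblocks} holds with $\eps=C\sqrt\delta\ln(2/\delta)$ if $p=2$, and with $\eps=C_p\delta^\gamma$ if $0<p<2$.
\end{lemma}

\begin{proof}
Fix a dyadic partition. Let $P$ be the orthogonal projector of $\CC^m$ onto $E$. Assumption \eqref{leverage} says that
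\begin{equation}
\sum_{k=1}^m|P_{ik}|^2=P_{ii}\leq\delta .
\label{rows}
\end{equation}
When dealing with the block $B_j$, we set $\zeta:=\sum_{k\in B_j}g_kPe_k$, so that
\[
\sum_{k\in B_j}g_k\re(Py)_k=\re\langle y,\zeta\rangle,\qquad y\in\CC^m .
\]
Whenever \eqref{penalty} holds, Lemmas \ref{linearization} and \ref{contraction} give
\begin{equation}
\Delta(B_j,q)\leq c+\E\sup_{y\in E}\big[20\re\langle y,\zeta\rangle-R(y)\big].
\label{linear}
\end{equation}

\medskip\noindent
\emph{The case $p=2$.}
Let $F_l$ be the span of the vectors $Pe_i$ with $i\in B_0\cup\dots\cup B_l$, and $F_{-1}=\{0\}$. Let $\Pi_l$ be the orthogonal projector onto $F_l\cap F_{l-1}^\perp$, whose rank is at most $2^l$. We take
\[
q_j(z):=\sum_{l\leq j}b_{j-l}|\Pi_lz|^2,\qquad b_r:=\min(\delta,2^{-r})^{1/2}.
\]
Then $\sum_jq_j(z)\leq b|z|^2$, where $b:=\sum_{r\geq0}b_r\leq C\sqrt\delta\ln(2/\delta)$. We have $\zeta\in F_j$, and
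\[
\E|\Pi_l\zeta|^2=2\sum_{k\in B_j}|\Pi_le_k|^2\leq2\min(\delta2^j,2^l)=2^{j+1}b_{j-l}^2 .
\]
Since $\E|\theta|^2=4$, we can apply \eqref{linear} with $q=tq_j$, $R=q/4$ and $c=0$. This yields
\[
\Delta(B_j,tq_j)\leq\frac{400}t\sum_{l\leq j}\frac{\E|\Pi_l\zeta|^2}{b_{j-l}}\leq\frac{800}t\,b\,2^j,
\]
and we sum over $t=2^k$.

\medskip\noindent
\emph{The depth of an index.}
For $p<2$, each index will give most of its slack to a few consecutive blocks. Define
\[
\xi_{ij}:=\Big(\sum_{k\in B_j}|P_{ik}|^2\Big)^{1/2},\qquad\rho_{ij}:=\xi_{ij}^2/\delta .
\]
By \eqref{rows}, $\rho_{ij}\leq1$ and $\sum_i\rho_{ij}\leq2^j$. By Khintchine's and Jensen's inequalities,
\begin{equation}
\E|\zeta_i|^s\leq C(s)\,\xi_{ij}^s,\qquad s\geq2.
\label{moments}
\end{equation}
The depth $\ell(i)$ is the smallest integer $l\geq0$ such that $\rho_{ij}\geq2^{-(l-j)/2}$ for some $j\leq l$. If there is none, all the $\xi_{ij}$ vanish and we set $\ell(i)=\infty$. We have
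\begin{equation}
\#\{i:\ell(i)\leq l\}\leq\sum_{j\leq l}2^j2^{(l-j)/2}\leq4\cdot2^l,
\label{count}
\end{equation}
and, by minimality of $\ell(i)$,
\begin{equation}
\rho_{ij}^2\leq2\cdot2^{-(\ell(i)-j)},\qquad j<\ell(i).
\label{decay}
\end{equation}

\medskip\noindent
\emph{The case $1<p<2$.}
Let $p'=p/(p-1)>2$, and choose $a=a(p)>0$ such that $a(p'-1)\leq\min(\frac12,\frac{p'-2}4)$. We take
\[
q_j(z):=\sum_{i=1}^m\beta_{ij}|z_i|^p,\qquad\beta_{ij}:=\sqrt\delta\,2^{-a|j-\ell(i)|},
\]
so that $\sum_j\beta_{ij}\leq C_p\sqrt\delta$ for each $i$.

Fix $j$ and $t\geq1$. The indices with $\xi_{ij}=0$ have $\zeta_i=0$, and we omit them from the sums below. Define $T_i>0$ by $\xi_{ij}T_i=t\beta_{ij}T_i^p$. With $r:=(1+p)/2\in(1,p)$, let
\[
R(y):=\frac1{\E|\theta|^r}\sum_i\xi_{ij}T_i\,|y_i/T_i|^r .
\]
Then
\[
\E_\theta R(y(\mathbf z))=\sum_i\xi_{ij}T_i\,(f_i/T_i^p)^{r/p}\leq\sum_i\xi_{ij}T_i\,(1+f_i/T_i^p)\leq\sum_i\xi_{ij}T_i+tq_j(\mathbf z).
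\]
By Young's inequality, the supremum in \eqref{linear} is at most $C_p\sum_i\xi_{ij}T_i|\zeta_i/\xi_{ij}|^{r/(r-1)}$. Using \eqref{moments}, we arrive at
\[
\Delta(B_j,tq_j)\leq C_p\sum_i\xi_{ij}T_i=C_p\,t^{1-p'}\sqrt\delta\,\sum_i\rho_{ij}^{p'/2}\,2^{a(p'-1)|j-\ell(i)|}.
\]
In the last sum, the indices with $\ell(i)\leq j$ contribute at most $\sum_{l\leq j}4\cdot2^l2^{(j-l)/2}\leq C2^j$, by \eqref{count}. The other ones contribute at most $C_p\sum_i\rho_{ij}\leq C_p2^j$, by \eqref{decay}. We conclude by summing over $t=2^k$.

\medskip\noindent
\emph{The case $0<p\leq1$.}
Now $\theta$ has no first moment, and $R$ cannot be convex. We shall round the large coordinates of $y$ and treat them by a union bound. Let
\[
a:=\frac p{21},\qquad\beta_{ij}:=\delta^a2^{-a|j-\ell(i)|},\qquad\eta:=\frac{\delta^a}{40}.
\]
Fix $j$, and call $i$ \emph{shallow} if $2^{\ell(i)}\leq\delta2^j$. Set $\tau_i:=1$ for shallow indices and $\tau_i:=\xi_{ij}$ otherwise. From \eqref{count} we get
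\begin{equation}
\sum_i\tau_i^2\leq5\delta2^j\quad\text{and}\quad\sum_{i\text{ shallow}}\beta_{ij}^{-1}\leq C\delta^{1-2a}2^j .
\label{shallow}
\end{equation}
If $i$ is not shallow, then
\begin{equation}
\tau_i^{4a}\leq2\beta_{ij}\quad\text{and}\quad\tau_i^{2a}\leq40\eta .
\label{deep}
\end{equation}
The second bound holds since $\tau_i^2\leq\delta$. The first one follows from \eqref{decay} if $\ell(i)>j$, and from $\beta_{ij}\geq\delta^{2a}$ if $\ell(i)\leq j$. The coordinates $y_i$ with $\tau_i=0$ have no influence on the entries of $Py$ in $B_j$, and we omit them in the following decomposition.

Let $T_i:=\tau_i^{-1/3}$. For $y\in E$, write $y_i=T_ik_i+b_i$, where $k_i\in\mathbb Z+{\rm i}\mathbb Z$ is a nearest lattice point to $y_i/T_i$, chosen by a fixed rule. Then $|b_i|\leq\min(|y_i|,T_i)$ and $|k_i|\leq2|y_i|/T_i$. We define
\[
R(y):=\sum_iR_i(y_i),\qquad R_i(y_i):=\tau_i^{1/2}|b_i|^{3/2}+\eta^{-1}L_i(k_i),
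\]
where $L_i(0):=0$ and $L_i(k):=\ln(|k|^3/\tau_i^2)$ for $k\neq0$. Note that $\sum_ke^{-L_i(k)}\leq1+C\tau_i^2$.

Let us check \eqref{penalty}. For $y=y(\mathbf z)$, \eqref{tail} gives $\mathbb P(|y_i|\geq s)\leq C_pf_is^{-p}$. If $i$ is not shallow, we integrate this tail, and use $T_i^{-p}=\tau_i^{7a}$ and \eqref{deep}:
\[
\E_\theta R_i(y_i)\leq C_pf_i\,\tau_i^{7a}\Big(1+\eta^{-1}\ln\frac e{\tau_i^2}\Big)\leq C_p\beta_{ij}f_i .
\]
If $i$ is shallow, then $R_i(y_i)\leq1+C_p\eta^{-1}|y_i|^{p/2}$, and so
\[
\E_\theta R_i(y_i)\leq1+C_p\eta^{-1}\sqrt{f_i}\leq\beta_{ij}f_i+C_p\eta^{-2}\beta_{ij}^{-1}.
\]
In view of \eqref{shallow}, \eqref{penalty} holds with $c=C_p\delta^{1-4a}2^j$ and with the slack
\[
q_j(z):=C_p\sum_{i=1}^m\beta_{ij}|z_i|^p+\delta^a\sum_{i\in B_j}|z_i|^p .
\]
These slacks satisfy $\sum_jq_j(z)\leq C_p\delta^a\sum_i|z_i|^p$.

We now bound the supremum in Lemma \ref{linearization}. For a lattice vector $k=(k_i)$, write $Tk=(T_ik_i)$ and
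\[
U_k:=\sup_b\Big[20\sum_{l\in B_j}g_l\,\phi\big(\re(P(Tk)+Pb)_l\big)-\sum_i\tau_i^{1/2}|b_i|^{3/2}\Big],
\]
where $b$ runs over all complex vectors. As $y=Py$ on $E$, that supremum is at most
\[
U:=\sup_k\Big[U_k-\eta^{-1}\sum_iL_i(k_i)\Big].
\]
By Lemma \ref{contraction}, Young's inequality, \eqref{moments} and $\xi_{ij}\leq\tau_i$,
\[
\E U_k\leq\E\sup_b\Big[20\re\langle b,\zeta\rangle-\sum_i\tau_i^{1/2}|b_i|^{3/2}\Big]\leq C\sum_i\frac{\E|\zeta_i|^3}{\tau_i}\leq C\sum_i\tau_i^2 .
\]
Moreover $U_k$ is $20$-Lipschitz in each variable $g_l$. For a $20$-Lipschitz function $\psi$ and independent Laplace variables $g,g'$, symmetrization gives
\[
\E\,e^{\eta(\psi(g)-\E\psi(g))}\leq\E\cosh\big(20\eta(g-g')\big)=(1-400\eta^2)^{-2}\leq e^{C\eta^2}.
\]
Integrating one variable at a time, we obtain $\E\,e^{\eta(U_k-\E U_k)}\leq e^{C\eta^22^j}$. Therefore, by Jensen's inequality and \eqref{shallow},
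\[
\E U\leq\frac1\eta\ln\sum_ke^{-\sum_iL_i(k_i)}\,\E\,e^{\eta U_k}\leq C\eta2^j+\frac C\eta\sum_i\tau_i^2\leq C\delta^a2^j .
\]
Since $1-4a\geq a$, this proves $\Delta(B_j,tq_j)\leq\Delta(B_j,q_j)\leq C_p\delta^a2^j$ for $t\geq1$. For large $t$, the second term of $q_j$ gives the better bound
\[
\Delta(B_j,tq_j)\leq\sum_{i\in B_j}\E\max(g_i-t\delta^a,0)\leq\frac{2^j}{t\delta^a}.
\]
Summing the smaller of the two bounds over $t=2^k$, we find $C_p\delta^a\ln(2/\delta)2^j$, which is at most $C_p\delta^{p/22}2^j$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{partition}:}
Let $\pi$ and $\pi'$ be the densities given by Lemmas \ref{allblocks} and \ref{slacks} for the exponents $p$ and $2$, and let $\upsilon$ be uniform on $[-1,1]$. We apply Lemma \ref{balancing} in $\R^{4m+1}$ to
\[
\pi\otimes\pi\otimes\pi'\otimes\pi'\otimes\upsilon\quad\text{and}\quad a_i=\tfrac1{160}(e_i,-e_i,e_i,-e_i,1).
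\]
Total variation is subadditive for products, so the distance to the translate by $6a_i$ is at most $(4\cdot12+3)/160\leq\frac13$. The measure is concentrated on a convex set, the product of four dual cones and $[-1,1]$. The first two factors give $\bar\pi\pm\sigma/160\in\cC^*$, that is,
\[
\frac1{160}\Big|\sum_{i=1}^m\sigma_i|z_i|^p\Big|\leq\sum_{i=1}^m\bar\pi_i|z_i|^p\leq C_p\delta^\gamma\sum_{i=1}^m|z_i|^p,\qquad z\in E.
\]
This is \eqref{KSp}. The last three factors give \eqref{KS2} in the same way.
\hfill$\Box$

\bigskip\noindent
{\bf Proof of Theorem \ref{equal}:}
We use repeated halving, as in \cite{NOU,DC}. Let $\delta_*:=c_p\eps^{1/\gamma}$, with $c_p\in(0,1)$ small. By the law of large numbers, for some $M\geq4\kappa/\delta_*$ there are points $x^1,\dots,x^M$ that satisfy \eqref{framing} with weights $1/M$ and accuracy $\eps/8$, as well as
\[
\frac1M\sum_{i=1}^M|v(x^i)|^2\geq\frac12\int_D|v|^2d\mu,\qquad v\in V_n.
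\]
Let $\delta_l:=4\kappa2^l/M$, and let $L$ be the first integer with $\delta_L>\delta_*$. Starting from $S_0=\{1,\dots,M\}$, we construct sets $S_0\supset\dots\supset S_L$ such that
\begin{equation}
\frac{2^l}M\sum_{i\in S_l}|v(x^i)|^2\geq\frac14\int_D|v|^2d\mu,\qquad v\in V_n.
\label{lowerframe}
\end{equation}
By \eqref{nikolskii} and \eqref{lowerframe}, the restriction of $V_n$ to $S_l$ satisfies \eqref{leverage} with $\delta=\delta_l$. In particular $|S_l|\geq1/\delta_l$. For $l<L$, we let $S_{l+1}$ be the set of indices that receive the sign $+1$ in Theorem \ref{partition}.

At this step the sums of squares are halved, with relative error at most $C\sqrt{\delta_l}\ln(2/\delta_l)$. Since the $\delta_l$ grow geometrically, these errors add up to less than $\frac12$ when $c_p$ is small, which propagates \eqref{lowerframe}. The cardinality and the sums of $p$-th powers are halved with relative error at most $C_p\delta_l^\gamma$, and these errors add up to less than $\eps/8$. Hence, for $v\neq0$ in $V_n$,
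\[
(1-\eps/8)^2e^{-\eps/8}\leq\frac1{|S_L|}\sum_{i\in S_L}\frac{|v(x^i)|^p}{\|v\|^p}\leq\frac{e^{\eps/4}}{1-\eps/8},
\]
which implies \eqref{framing}. Finally $|S_L|\leq2M2^{-L}\leq8\kappa/\delta_*$.
\hfill$\Box$

\section{Comparison with related results}

The framing \eqref{framing} was first studied in the geometry of Banach spaces, because the map $v\mapsto(w_i^{1/p}v(x^i))_{i\leq m}$ is then an almost isometric embedding. For $p=1$, the norms of subspaces of $L^1$ are the support functions of zonoids. In these terms, Theorem \ref{weighted} reads as follows.

\begin{corollary}
Let $0<p\leq2$ and $\eps\in(0,1)$. Every $n$-dimensional subspace of $L^p$ embeds linearly into $\ell_p^m$ with $m\leq Cn/\eps^2$ and distortion at most $\big(\frac{1+\eps}{1-\eps}\big)^{1/p}$. For every centered zonoid $Z\subset\R^n$, there is a sum $Z'$ of at most $Cn/\eps^2$ segments such that $(1-\eps)Z\subset Z'\subset(1+\eps)Z$.
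\end{corollary}

Schechtman \cite{Sch} obtained polynomial bounds by random sampling, and Bourgain, Lindenstrauss and Milman \cite{BLM} reached the right power of $n$. For fixed $\eps$, Talagrand proved the bounds $n\log n$ for $p=1$ \cite{T1} and $n\log n\,(\log\log n)^2$ for $1<p<2$ \cite{T2}. The range $p<1$ was treated, up to logarithms, in \cite{SZ}. Dai and Kosov \cite{DK1} recently obtained $n\log n$ for all $0<p<2$. This is the limit of independent sampling, because of the coupon collector's problem.

A linear budget was known for $p=2$ from \cite{BSS}, with equal weights from \cite{MSS,LT}, and for $p=1$ with general weights from Reis and Rothvoss \cite{RR2}. For $p>2$, Dai and Kosov \cite{DK2} proved the optimal order $n^{p/2}$, with equal weights when $\kappa=\mathcal O(n)$. Their partition theorem rests on the Lov\'asz local lemma and on a sum over scales that converges only for $p>2$. Together with Theorems \ref{weighted} and \ref{equal}, it shows that the worst-case budget has the exact order $n^{\max(1,p/2)}$ for every $0<p<\infty$. The following table gives the orders in $n$ for fixed $\eps$, assuming $\kappa=\mathcal O(n)$ in the case of equal weights.

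\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
exponent & earlier, general weights & earlier, equal weights & here, both cases\\
\hline
$0<p<1$ & $n\log n$ \cite{DK1} & $n\log n$ \cite{DK1} & $n$\\
\hline
$p=1$ & $n$ \cite{RR2} & $n\log n$, see \cite{DK1} & $n$\\
\hline
$1<p<2$ & $n\log n$ \cite{DK1} & $n\log n$ \cite{DK1} & $n$\\
\hline
\end{tabular}
\end{center}

Several ingredients of the proofs are borrowed. Sparsification by repeated partial coloring is the scheme of Reis and Rothvoss \cite{RR1,RR2}, and the search for a partial coloring by maximizing a random linear form is due to Eldan and Singh \cite{ES}. Stable combinations are a classical way of encoding sums of $p$-th powers, notably in Indyk's sketches \cite{I}, and the contraction principle was brought to this subject in \cite{T1}. Lemma \ref{balancing} comes from \cite{GFL,KaL}. The entropy bound in Lemma \ref{oneblock} is a discrete analogue of the drift representation of entropy, see \cite{L}. What is new here is the application of stable combinations to the dual certificates, in Lemmas \ref{linearization} to \ref{partial}, and the construction of nearly translation invariant measures on $\cC^*$, in Lemmas \ref{oneblock} to \ref{slacks}.

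\section{Computational aspects}

For $p=2$, weighted samples of linear size can be generated in polynomial time \cite{BSS,DCh}. For $p<2$, our results only assert existence.

The proof of Theorem \ref{weighted} does describe a procedure. Starting from $M$ points, it performs $\mathcal O(\log M)$ rounds, each of which maximizes a random linear form over a convex set. The stable variables appear only in the analysis. However, the convex set has one constraint for each $v\in V_n$. In the example of Remark \ref{sharp}, these constraints include all the cuts of a bipartite graph, and we have no efficient way of finding a violated one. The proof of Theorem \ref{partition} is less explicit, since it also relies on a separation argument and on Lemma \ref{balancing}.

Two questions thus remain open. The first one is whether a sample of size $\mathcal O(n/\eps^2)$ can be computed in polynomial time when $p<2$. The second one concerns the exponent $\gamma=p/22$, which we have not tried to optimize. In view of Theorem \ref{weighted}, it is natural to expect that Theorems \ref{equal} and \ref{partition} hold with $\gamma=\frac12$ for $p\leq1$ as well.

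\end{document}
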